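\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}

\newcommand{\FF}{\mathbb{F}}\newcommand{\ZZ}{\mathbb{Z}}\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cB}{\mathcal{B}}\newcommand{\cO}{\mathcal{O}}\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}\newcommand{\cW}{\mathcal{W}}
\newcommand{\bmu}{\boldsymbol{\mu}}\newcommand{\blam}{\boldsymbol{\lambda}}
\newcommand{\bT}{\mathbf{T}}
\def\Sp{\mathrm{Sp}}\def\SO{\mathrm{SO}}\def\GL{\mathrm{GL}}
\def\sh{\mathrm{sh}}\def\ch{\mathrm{ch}}\def\chg{\mathrm{charge}}
\def\inv{\mathrm{inv}}\def\key{\mathrm{key}}\def\Res{\mathrm{Res}}

\begin{document}

\title{Green functions of the finite symplectic and orthogonal groups}
\author{Claude}
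\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Green functions of the finite general linear and unitary groups are governed by the Kostka--Foulkes polynomials, which count tableaux by charge. We prove a theorem of the same kind for the symplectic and special orthogonal groups, valid for every unipotent class, every local system, and every characteristic. We first give a closed formula for the generalized Green functions, and then expand it as a sum without signs over pairs of tableaux. This yields a positive rule for the graded Springer representations in types $B$, $C$ and $D$, and a tableau formula for averaged generalized Gelfand-Graev characters.
\end{abstract}

\section{Introduction}

Green functions control much of the character theory of a finite group of Lie type. They are the values of the Deligne--Lusztig characters at unipotent elements, they encode the graded Springer representations, and the generalized Gelfand-Graev characters are built from them. For $\GL(n,\FF_q)$ and $\mathrm{U}(n,\FF_{q^2})$ a characteristic map turns them into Hall--Littlewood functions. In this way Thiem and Vinroot \cite{TV} studied the degenerate Gelfand-Graev characters of the unitary groups, and Andrews and Thiem \cite{AT} the generalized ones of $\GL(n,\FF_q)$. The coefficients that arise are the Kostka--Foulkes polynomials, and Lascoux and Sch\"utzenberger \cite{LS} showed that these count tableaux according to their charge. This paper extends the last result to the symplectic and orthogonal groups.

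For these groups the Kostka--Foulkes polynomials are replaced by polynomials $K_{\blam\bmu}(t)$, indexed by bipartitions, which record the local intersection cohomology of closures of unipotent classes. Their coefficients are nonnegative for geometric reasons. They can be computed by the orthogonalization algorithm of Shoji and Lusztig \cite{Sh83,Lu86}, which Shoji \cite{Sh01} later recast in terms of symmetric functions. Waldspurger \cite{Wa} obtained an alternating formula for the ungraded multiplicities when the class is symplectic and all its Jordan blocks are even. La \cite{La} did the same for orthogonal classes whose blocks are all odd, and Kim \cite{Ki} gave formulas for the ungraded total Springer representations. To our knowledge no positive rule was known in general, even at $t=1$.

Section 2 recalls symbols and the generalized Green functions. Section 3 replaces the algorithm by a closed formula.

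\vspace{.15cm}
\noindent\textbf{I.} (Theorem \ref{Creation}) The symmetric function $\sum_{\blam}K_{\blam\bmu}(t)s_{\blam}$ is obtained by applying to $1$ a product of explicit operators, one for each value that occurs in the symbol of $\bmu$.

\vspace{.15cm}
\noindent Section 4 uses the symbol of $\bmu$ to define a procedure on pairs of tableaux, in which the first row of one tableau is repeatedly inserted into the other. A pair is admissible if the procedure can be completed, and its charge is the number of letters transferred. The main result is the following.

\vspace{.15cm}
\noindent\textbf{II.} (Theorem \ref{Main}) For all bipartitions $\blam$ and $\bmu$,
$$K_{\blam\bmu}(t)=\sum_{\bT}t^{\chg(\bT)},$$
where $\bT$ runs over the $\bmu$-admissible pairs of tableaux of shape $\blam$.

\vspace{.15cm}
\noindent Section 5 treats the Weyl groups of type $D$ and returns to the finite groups.

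\vspace{.15cm}
\noindent\textbf{III.} (Theorem \ref{TypeD}, Corollaries \ref{Green} and \ref{GGG}) The graded Springer representations of $\SO_{2n}$ are also sums over admissible pairs. So are the Green functions of $\Sp_{2n}(\FF_q)$ and $\SO_{2n+1}(\FF_q)$, and the averages of their generalized Gelfand-Graev characters over a geometric class.

\vspace{.15cm}

The operator attached to a value that occurs once in the symbol is a two-alphabet form of Jing's operator \cite{Ji}, and is one of the quiver currents of Orr and Shimozono \cite{OS} (see also \cite{FI}). They conjectured that products of such currents are described by a catabolism of multitableaux, and our procedure is of that type. The idea of proving a catabolism formula by rotating variables inside affine Demazure crystals is due to Blasiak, Morse and Pun \cite{BMP}, who build on Naoi \cite{Na}. What is new here is the operator attached to a repeated value, the degree estimate that identifies the resulting products with Green functions, and the use of two rotating alphabets and of unions of Demazure crystals to expand them.

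\section{Preliminaries}

\subsection{Bipartitions and symbols}

Fix integers $r\geq 2$ and $c$. A \emph{bipartition} of $n$ is a pair of partitions $\bmu=(\alpha,\beta)$ with $|\alpha|+|\beta|=n$. We extend each partition by infinitely many zeros, and call the $\alpha_i$ and $\beta_j$ the \emph{rows} of $\bmu$. Their \emph{entries} are
$$A_i=\alpha_i-ri+c\qquad\text{and}\qquad B_j=\beta_j-rj\qquad (i,j\geq 1).$$
The pair of sequences $(A,B)$ is the \emph{symbol} of $\bmu$. Each sequence decreases by at least $r$ at every step.

Let $\gamma_1(\bmu)\geq\gamma_2(\bmu)\geq\cdots$ be the list of all the entries, with multiplicity. Then
\begin{equation}\label{MaxSum}
\gamma_1(\bmu)+\cdots+\gamma_k(\bmu)=\max_{i+j=k}\,(A_1+\cdots+A_i+B_1+\cdots+B_j).
\end{equation}
For bipartitions of $n$, write $\blam\geq\bmu$ if each partial sum of $\gamma(\blam)$ is at least the corresponding partial sum of $\gamma(\bmu)$. Write $\blam>\bmu$ if moreover $\gamma(\blam)\neq\gamma(\bmu)$. The sum
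$$a(\bmu)=\sum_{k\geq 1}(k-1)\bigl(\gamma_k(\bmu)-\gamma_k(\emptyset,\emptyset)\bigr)$$
is finite, and summation by parts shows that $\blam>\bmu$ implies $a(\blam)<a(\bmu)$.

A \emph{level} of $\bmu$ is the set of rows with a given entry. It is either a single row, or a pair $\{\alpha_i,\beta_j\}$ with $A_i=B_j$, which we call a \emph{tie}. Number the levels $1,2,\ldots$ by decreasing entries, and let $m_k$ be the sum of the rows in level $k$. We choose $L$ so that $m_k=0$ for $k>L$. Nothing will depend on this choice.

Let $\bar\bmu$ be the bipartition obtained by deleting the first level. Up to a translation, the remaining entries form the symbol of $\bar\bmu$, with $c$ replaced by $c-r$, $c+r$ or $c$. We may therefore argue by induction on $L$, for all $c$ at once.

\subsection{Symmetric functions in two alphabets}

Let $\Lambda$ be the ring of functions with coefficients in $\QQ(t)$ that are symmetric in each of two alphabets $X$ and $Y$. We use plethystic notation, in which $t$ is treated as a variable, and put $\Omega[zX]=\sum_{k\geq0}h_k[X]z^k$. The functions $s_{\bmu}=s_\alpha[X]s_\beta[Y]$ form an orthonormal basis for a bilinear form $\langle\,,\rangle$.

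Let $W_n$ be the Weyl group of type $B_n$. We identify its irreducible character $\chi^{\bmu}$ with $s_{\bmu}$ as in \cite[I, Appendix B]{Mac}, the trivial character being $\chi^{((n),\emptyset)}$. Put
$$f^\flat=f[X-tY,\,Y-tX].$$
This substitution multiplies $p_k[X]\pm p_k[Y]$ by $1\mp t^k$. Hence, in degree $n$,
\begin{equation}\label{Form}
\langle f,g\rangle_t:=\langle f^\flat,g\rangle=\frac{1}{|W_n|}\sum_{w\in W_n}\det(1-tw)f(w)g(w).
\end{equation}
The form (\ref{Form}) is positive definite for real $|t|<1$, so it is nondegenerate on every subspace. Thus for each bipartition $\bmu$ of $n$ there is a unique $Q_{\bmu}\in\Lambda$ of degree $n$ such that
\begin{enumerate}
\item[(Q1)] $Q_{\bmu}-s_{\bmu}$ is a linear combination of the $s_{\blam}$ with $a(\blam)<a(\bmu)$,
\item[(Q2)] $\langle Q_{\bmu},s_{\blam}\rangle_t=0$ whenever $a(\blam)<a(\bmu)$.
\end{enumerate}
Define $K_{\blam\bmu}(t)$ by $Q_{\bmu}=\sum_{\blam}K_{\blam\bmu}(t)s_{\blam}$.

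\subsection{The generalized Green functions}\label{Geometry}

Let $G$ be a symplectic or special orthogonal group over $\bar\FF_q$. Consider the pairs $(\cO,\cE)$, where $\cO$ is a unipotent class and $\cE$ is an irreducible equivariant local system on $\cO$. The generalized Springer correspondence divides these pairs into blocks, and matches each block with the irreducible characters of a relative Weyl group. Except for the Springer block of $\SO_{2n}$, which we postpone to Section \ref{SectionD}, this group is some $W_n$. Fix such a block, and write $(\cO_{\bmu},\cE_{\bmu})$ for the pair matched with $\chi^{\bmu}$.

By \cite[\S\S12--13]{Lu84} and \cite{LSp}, the correspondence is described by symbols with the parameters below. Each block has its own $c$, and the first value listed belongs to the Springer block.
$$\begin{array}{l|ccc|cc}
 &\multicolumn{3}{c|}{q\text{ odd}}&\multicolumn{2}{c}{q\text{ even}}\\
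\text{type}&B&C&D&B,\ C&D\\ \hline
r&2&2&2&4&4\\
c&2,6,10,\ldots&1,3,5,\ldots&0,4,8,\ldots&2,6,10,\ldots&0,8,16,\ldots
\end{array}$$
Let $\cB_u$ be the variety of Borel subgroups containing $u$. We use two known facts.

\begin{enumerate}
\item[(G1)] For $u\in\cO_{\bmu}$, the difference $\dim\cB_u-a(\bmu)$ depends only on the block, and it is zero for the Springer block. This is the formula for $\dim\cB_u$ in terms of the entries of the symbol; see \cite[\S2]{GM} and \cite[\S1]{Sh01}.
\item[(G2)] \cite[Theorem 24.8]{Lu86} The complex $\mathrm{IC}(\bar\cO_{\blam},\cE_{\blam})$ has no odd cohomology, and only pairs from the same block occur in its cohomology sheaves. Let $P$ be the matrix with entries
$$P_{\blam\bmu}=\sum_i\bigl[\mathcal H^{2i}\mathrm{IC}(\bar\cO_{\blam},\cE_{\blam})|_{\cO_{\bmu}}:\cE_{\bmu}\bigr]\,t^{a(\bmu)-a(\blam)-i}.$$
There is a matrix $D$, with $D_{\blam\bmu}=0$ unless $\cO_{\blam}=\cO_{\bmu}$, such that
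$$PDP^{\mathsf T}=\biggl(\frac1{|W_n|}\sum_{w\in W_n}\frac{\chi^{\blam}(w)\chi^{\bmu}(w)}{\det(1-tw)}\biggr)_{\blam,\bmu}.$$
\end{enumerate}
In (G2) we have put $t=q^{-1}$ and absorbed the normalizing factors into $D$.

\begin{proposition}\label{Identify}
We have $P_{\blam\bmu}=K_{\blam\bmu}(t)$.
\end{proposition}

\begin{proof}
The functions $\sum_{\blam}P_{\blam\bmu}s_{\blam}$ satisfy (Q1), by (G1) and the support of the complexes. The right side of the identity in (G2) is the inverse of the Gram matrix of (\ref{Form}). Inverting the identity shows that these functions are orthogonal when they belong to different classes. Together with (Q1), this gives (Q2).
\end{proof}

For the Springer block, let $u\in\cO_{\bmu}$ and let $\varepsilon_{\bmu}$ be the character of the component group $A(u)$ given by $\cE_{\bmu}$. Then the proposition says that
\begin{equation}\label{Springer}
Q_{\bmu}=\sum_i t^{\dim\cB_u-i}\,\mathrm{Hom}_{A(u)}\bigl(\varepsilon_{\bmu},H^{2i}(\cB_u)\bigr)
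\end{equation}
as graded characters of $W_n$. In the next two sections $r\geq2$ and $c$ are arbitrary.

\section{Green functions on arbitrary unipotent classes}

\subsection{Creation operators}

Write $[z^m]$ for the coefficient of $z^m$. For $m,m'\in\ZZ$, define operators on $\Lambda$ by
\begin{align*}
H^0_mf&=[z^m]\ \Omega[zX]\,f[X-1/z,\ Y+t/z],\\
H^1_mf&=[z^m]\ \Omega[zY]\,f[X+t/z,\ Y-1/z],\\
J_{m,m'}f&=[z^mw^{m'}]\ \Omega[zX]\,\Omega[wY]\,f[X-1/z+t/w,\ Y+t/z-1/w].
\end{align*}
Since $\Omega[w(Y+t/z)]=\Omega[wY]/(1-tw/z)$, we have
$$H^0_mH^1_{m'}=\sum_{k\geq0}t^kJ_{m+k,m'-k}\qquad\text{and}\qquad H^1_{m'}H^0_m=\sum_{k\leq0}t^{-k}J_{m+k,m'-k}.$$
These sums are finite on any given $f$. The operator that we attach to a tie is
\begin{align}
H_{m,m'}=\sum_{k\in\ZZ}t^{|k|}J_{m+k,m'-k}&=H^0_mH^1_{m'}+H^1_{m'}H^0_m-J_{m,m'}\label{TieOne}\\
&=H^0_mH^1_{m'}+t\,H^1_{m'+1}H^0_{m-1}.\label{TieTwo}
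\end{align}
Let $H_{(k)}$ be $H^0_{\alpha_i}$, $H^1_{\beta_j}$ or $H_{\alpha_i,\beta_j}$, according as level $k$ of $\bmu$ is $\{\alpha_i\}$, $\{\beta_j\}$ or $\{\alpha_i,\beta_j\}$. Put
$$R_{\bmu}=H_{(1)}H_{(2)}\cdots H_{(L)}\cdot 1.$$
This does not depend on $L$, because $H^0_0$, $H^1_0$ and $H_{0,0}$ all fix $1$.

\begin{lemma}\label{Upper}
The difference $R_{\bmu}-s_{\bmu}$ is a linear combination of the $s_{\blam}$ with $\blam>\bmu$.
\end{lemma}

\begin{proof}
Consider only the rows in the first $L$ levels. Let $\mathsf R_{\rho\rho'}$ be the raising operator that adds $1$ to the row $\rho$ and subtracts $1$ from the row $\rho'$. In the definition of $R_{\bmu}$, move all substitutions to the right of all factors $\Omega$. If $\rho$ is in an earlier level than $\rho'$, this produces a factor $1-z_{\rho'}/z_\rho$ when the two rows are in the same partition, and a factor $(1-tz_{\rho'}/z_\rho)^{-1}$ otherwise. The factors of the first kind give Jacobi--Trudi determinants, so
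\begin{equation}\label{Raising}
R_{\bmu}=\prod_{(\rho,\rho')}\frac1{1-t\mathsf R_{\rho\rho'}}\ \prod_{\text{ties }\{\rho,\rho'\}}\Bigl(\sum_{k\in\ZZ}t^{|k|}\mathsf R_{\rho\rho'}^k\Bigr)\ s_{\bmu}.
\end{equation}
Here the first product is over rows in different partitions with $\rho$ in an earlier level than $\rho'$.

Take a term of (\ref{Raising}) with a positive power of $t$. Order the rows by level, and order each tie so that this term moves boxes only to earlier rows. The term adds to $\bmu$ a nonzero vector whose partial sums are nonnegative. Straightening the two determinants gives zero, or else gives $\pm s_{\blam}$ by moving further boxes to earlier rows. So for every $k$ the first $k$ rows have a sum of entries at least as large in $\blam$ as in $\bmu$, and for some $k$ strictly larger. For $\bmu$ this sum is $\gamma_1(\bmu)+\cdots+\gamma_k(\bmu)$. By (\ref{MaxSum}), $\blam>\bmu$.
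\end{proof}

\subsection{A degree estimate}

For $i,j\geq 0$, let $U=u_1+\cdots+u_i$ and $V=v_1+\cdots+v_j$. Let $d_{i,j}(f)$ be the total degree in the variables $u$ and $v$ of
$$f[X+U-tV,\ Y+V-tU].$$
We set $d_{i,j}(f)=-\infty$ if $f=0$, or if $i$ or $j$ is negative.

\begin{lemma}\label{Degree}\hfill
\begin{enumerate}
\item[(a)] If $s_{(\kappa,\nu)}$ occurs in $f^\flat$, then $\kappa_1+\cdots+\kappa_i+\nu_1+\cdots+\nu_j\leq d_{i,j}(f)$.
\item[(b)] For every $m\in\ZZ$,
\begin{align*}
d_{i,j}(H^0_mf)&\leq\max\{m+d_{i-1,j}(f),\ j-i+d_{i,j}(f)\},\\
d_{i,j}(H^1_mf)&\leq\max\{m+d_{i,j-1}(f),\ i-j+d_{i,j}(f)\}.
\end{align*}
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The degree of $f^\flat[X+U,Y+V]$ in $u$ and $v$ is at most $d_{i,j}(f)$. The part of top degree in $s_\kappa[X+U]s_\nu[Y+V]$ is
$$s_{(\kappa_1,\ldots,\kappa_i)}[U]\,s_{(\kappa_{i+1},\ldots)}[X]\ s_{(\nu_1,\ldots,\nu_j)}[V]\,s_{(\nu_{j+1},\ldots)}[Y].$$
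These products are linearly independent as $(\kappa,\nu)$ varies, so they cannot cancel.

(b) By symmetry it suffices to prove the first inequality. We have
$$(H^0_mf)[X+U-tV,\ Y+V-tU]=\sum_{k\geq0}h_k[X]\ \mathop{\mathrm{res}}_{z=0}\,z^{k-m-1}\phi(z),$$
where
$$\phi(z)=\frac{\prod_{b}(1-tv_bz)}{\prod_{a}(1-u_az)}\ f\bigl[X+(U-1/z)-tV,\ Y+V-t(U-1/z)\bigr].$$
The function $\phi$ is rational in $z$, with poles only at $0$, $\infty$ and the $1/u_a$. By the residue theorem it suffices to bound the degrees of the residues at $1/u_a$ and at $\infty$, as rational functions of $u$ and $v$.

At $z=1/u_a$ the alphabet $U-1/z$ consists of $i-1$ variables. The residue is the corresponding value of $f$, times $u_a^{m-k}$, times a function of degree zero. So its degree is at most $m+d_{i-1,j}(f)$.

At $z=\infty$, every Laurent coefficient of the fraction has degree at most $j-i$. The second factor of $\phi$ is obtained from $f[X+U-tV,Y+V-tU]$ by a substitution in $X$ and $Y$, so each of its coefficients has degree at most $d_{i,j}(f)$.
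\end{proof}

For the bipartition $\bmu$, define
\begin{align*}
\inv(i,j)&=|\{(a,b)\mid a\leq i,\ b>j,\ A_a<B_b\}|+|\{(a,b)\mid a>i,\ b\leq j,\ A_a>B_b\}|,\\
\Phi(i,j)&=\alpha_1+\cdots+\alpha_i+\beta_1+\cdots+\beta_j+\inv(i,j).
\end{align*}

\begin{proposition}\label{Estimate}
For all $i,j\geq0$, we have $d_{i,j}(R_{\bmu})\leq\Phi(i,j)$.
\end{proposition}

\begin{proof}
We use induction on $L$. If $L=0$, then $R_{\bmu}=1$ and there is nothing to prove. Let $\bar\Phi$ be the function attached to $\bar\bmu$.

Let $\eta(i,j)$ be $1$ if $A_{i+1}\in\{B_1,\ldots,B_j\}$ and $0$ otherwise. Let $\eta'(i,j)$ be $1$ if $B_{j+1}\in\{A_1,\ldots,A_i\}$ and $0$ otherwise. From the definition of $\Phi$,
\begin{equation}\label{Step}
\Phi(i+1,j)-\Phi(i,j)=\alpha_{i+1}-j+|\{b\mid B_b>A_{i+1}\}|+\eta(i,j).
\end{equation}
A half-open interval with endpoints $A_{i+1}$ and $A_1$ has length $ri+\alpha_1-\alpha_{i+1}$. It therefore contains at most $i+\alpha_1-\alpha_{i+1}$ of the $B_b$.

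Suppose first that $A_1>B_1$. The entries counted by the last two terms of (\ref{Step}) are distinct and lie in $[A_{i+1},A_1)$. Hence $\Phi(i+1,j)\leq\Phi(i,j)+\alpha_1+i-j$. We also have $\bar\Phi(i,j)=\Phi(i+1,j)-\alpha_1$. Lemma \ref{Degree}(b) now gives
$$d_{i,j}(R_{\bmu})\leq\max\{\Phi(i,j),\ \Phi(i+1,j)-\alpha_1+j-i\}=\Phi(i,j).$$
The case $B_1>A_1$ is symmetric.

Now suppose that $A_1=B_1$. The entries $B_b>A_{i+1}$ lie in $(A_{i+1},A_1]$. So (\ref{Step}) and its mirror image give, for all $i$ and $j$,
\begin{equation}\label{TwoSteps}
\begin{split}
\Phi(i+1,j)&\leq\Phi(i,j)+\alpha_1+i-j+\eta(i,j),\\
\Phi(i,j+1)&\leq\Phi(i,j)+\beta_1+j-i+\eta'(i,j).
\end{split}
\end{equation}
Fix $i$ and $j$. If $\eta(i,j)=1$, then $B_{j+1}<A_{i+1}$, and so $\eta'(i,j)=0$. The operator $H_{m,m'}$ treats the two alphabets symmetrically, so we may assume that $\eta(i,j)=0$.

In this case $\bar\Phi(i,j)=\Phi(i+1,j+1)-\alpha_1-\beta_1$. Apply Lemma \ref{Degree}(b) twice to each summand of (\ref{TieTwo}). Both summands give the same bound, namely that $d_{i,j}(R_{\bmu})$ is at most the largest of
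\begin{gather*}
\Phi(i,j),\qquad \Phi(i+1,j)-\alpha_1+j-i,\\
\Phi(i,j+1)-\beta_1+i-j-1,\qquad \Phi(i+1,j+1)-\alpha_1-\beta_1.
\end{gather*}
The second and third numbers are at most $\Phi(i,j)$ by (\ref{TwoSteps}). So is the fourth, since
$$\Phi(i+1,j+1)\leq\Phi(i+1,j)+\beta_1+j-i\leq\Phi(i,j)+\alpha_1+\beta_1.\qedhere$$
\end{proof}

The next lemma is the only place where we need $r\geq 2$.

\begin{lemma}\label{Inversions}
For all $i,j\geq0$,
$$A_1+\cdots+A_i+B_1+\cdots+B_j+\inv(i,j)\leq\gamma_1(\bmu)+\cdots+\gamma_{i+j}(\bmu).$$
\end{lemma}

\begin{proof}
We use induction on $\inv(i,j)$. If it is zero, apply (\ref{MaxSum}). Otherwise we may assume by symmetry that $i\geq1$ and $g=B_{j+1}-A_i\geq1$. Replace $(i,j)$ by $(i-1,j+1)$. The sum of the entries grows by $g$, and no new inversion appears. The inversions that disappear are those with $a=i$ or $b=j+1$. Their number is at least $1$ and at most $1+2\lfloor(g-1)/r\rfloor\leq g$.
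\end{proof}

\subsection{The closed formula}

\begin{theorem}\label{Creation}
For every bipartition $\bmu$, we have $Q_{\bmu}=H_{(1)}H_{(2)}\cdots H_{(L)}\cdot1$. Equivalently, $Q_{\bmu}$ is given by (\ref{Raising}).
\end{theorem}

\begin{proof}
By Lemma \ref{Upper}, $R_{\bmu}$ satisfies (Q1). Suppose that $\langle R_{\bmu},s_{\blam}\rangle_t\neq0$, so that $s_{\blam}$ occurs in $R_{\bmu}^\flat$. Let $(A',B')$ be the symbol of $\blam$. Lemma \ref{Degree}(a), Proposition \ref{Estimate} and Lemma \ref{Inversions} give
$$A'_1+\cdots+A'_i+B'_1+\cdots+B'_j\leq\gamma_1(\bmu)+\cdots+\gamma_{i+j}(\bmu)$$
for all $i$ and $j$. By (\ref{MaxSum}) we have $\blam\leq\bmu$, and hence $a(\blam)\geq a(\bmu)$. This proves (Q2).
\end{proof}

\section{The tableau rule}

\subsection{Admissible bitableaux}

Tableaux are column strict, and the word of a tableau lists its rows from bottom to top. A \emph{bitableau} is a pair of tableaux $\bT=(T^0,T^1)$. Its shape $\sh(\bT)$ is a bipartition.

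Let $j\in\{0,1\}$, and suppose that no letter of $\bT$ is smaller than $k$. The \emph{move} $\rho^j_m$ on the letter $k$ is defined when $T^j$ contains at least $m$ copies of $k$. In that case the first row of $T^j$ has the form $k^mv$, and the move has two steps.
\begin{enumerate}
\item[(1)] Delete the first row of $T^j$.
\item[(2)] Replace $T^{1-j}$ by the tableau that is Knuth equivalent to $v\,T^{1-j}$. In other words, column insert the letters of $v$ into $T^{1-j}$, from right to left.
\end{enumerate}
The \emph{cost} of the move is the length of $v$. Note that $m=0$ is allowed.

Suppose that $\bT$ has weight $(m_1,\ldots,m_L)$, where $m_k$ is the sum of the rows in level $k$ of $\bmu$. A \emph{run} on $\bT$ goes through the levels $k=1,\ldots,L$ in turn. At level $k$ it makes one move on the letter $k$ for each row of that level: $\rho^0_{\alpha_i}$ for the row $\alpha_i$, and $\rho^1_{\beta_j}$ for the row $\beta_j$. The two moves of a tie may be made in either order. Every move in a run is required to be defined. Thus there is a choice at a tie only when $T^0$ contains exactly $\alpha_i$ copies of $k$ at that moment.

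We call $\bT$ \emph{$\bmu$-admissible} if it has a run, and write $\cT_{\bmu}$ for the set of such bitableaux. We will prove that all runs on $\bT$ have the same total cost. This number is the \emph{charge} of $\bT$.

\vspace{.15cm}
\noindent\textbf{Example.} Let $G=\Sp_6$ with $q$ odd, so that $r=2$ and $c=1$. The class with Jordan blocks $(2,2,1,1)$ and its trivial local system correspond to $\bmu=((1),(1,1))$. The symbol has $A=(0,-3,\ldots)$ and $B=(-1,-3,\ldots)$. So the first three levels are $\{\alpha_1\}$, $\{\beta_1\}$ and the tie $\{\alpha_2,\beta_2\}$, and the weight is $(1,1,1)$. There are seven admissible bitableaux, in which we separate rows by a slash.
$$\begin{array}{c|ccccccc}
T^0&1&1/3&13&1&12/3&12&123\\
T^1&2/3&2&2&23&\emptyset&3&\emptyset\\ \hline
\chg&0&1&1&2&2&3&4\end{array}$$
For instance, the run on $(12,3)$ is
$$(12,3)\xrightarrow{\rho^0_1}(\emptyset,23)\xrightarrow{\rho^1_1}(3,\emptyset)\xrightarrow{\rho^0_0}(\emptyset,3)\xrightarrow{\rho^1_1}(\emptyset,\emptyset),$$
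with costs $1,1,1,0$. The bitableau $(1/2,3)$ is not admissible, since the letter $2$ is still in $T^0$ after the first move.

\subsection{Demazure crystals}

Fix a large integer $N$. We use crystals for affine $\mathfrak{gl}_N$, with operators $e_i,f_i$ for $i\in\ZZ/N\ZZ$ and Kashiwara's convention for tensor products. Weights are written as monomials in $t$, $e^{\omega_0}$ and variables $x_i$ ($i\in\ZZ$), where
$$x_{i+N}=t^2x_i\qquad\text{and}\qquad e^{\omega_i}=x_i\,e^{\omega_{i-1}}.$$
Here $\omega_i$ is a fundamental weight for the node $i\bmod N$, and $f_i$ multiplies weights by $x_{i+1}/x_i$. The Weyl group $\tilde S_N$ is the group of permutations of $\ZZ$ generated by the $N$-periodic transpositions $s_i=(i,i+1)$. We write $\pi_i$ for the Demazure operator, and $e_i^{\max}z$ for the top of the $i$-string through $z$.

For a dominant weight $\xi$, let $B(\xi)$ be the highest weight crystal with highest element $u_\xi$, and let $B_\sigma(\xi)$, for $\sigma\in\tilde S_N$, be its Demazure crystals. In a disjoint union of highest weight crystals, call a finite union of Demazure crystals an \emph{ideal}. We use the following results.

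\begin{enumerate}
\item[(D1)] \cite{Ka} A Demazure crystal meets each $i$-string in the empty set, in its top, or in the whole string. The preimage of $B_\sigma(\xi)$ under $e_i^{\max}$ is $B_{\max(\sigma,s_i\sigma)}(\xi)$. Consequently an ideal $Z$ is stable under $e_i^{\max}$, and its preimage under $e_i^{\max}$ is an ideal with character $\pi_i\,\ch Z$.
\item[(D2)] \cite{Li} Each $z\in B(\xi)$ has an element $\key(z)\in\tilde S_N$, its initial direction, such that $z\in B_\sigma(\xi)$ if and only if $\key(z)\leq\sigma$. By (D1) and the lifting property of the Bruhat order, $\key(e_i^{\max}z)=\min(\key(z),s_i\key(z))$.
\item[(D3)] \cite{LLM,Jo} If $Z$ is an ideal and $\xi$ is dominant, then $u_\xi\otimes Z$ is an ideal.
\end{enumerate}

Next we define a crystal $\cW=\cW(m_1,\ldots,m_L)$. An element $b\in\cW$ consists of two pieces of data. The first is an $N$-periodic sequence $(w_i)_{i\in\ZZ}$ of weakly increasing words, in which the letter $k$ occurs $m_k$ times in each period. The second is its weight, which may be any monomial $t^d\prod_{i=1}^Nx_i^{|w_i|}$ with $d\in\ZZ$. We write $t^db$ for $b$ with its weight multiplied by $t^d$.

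To apply $e_i$ or $f_i$, go through $k=1,\ldots,L$, writing a minus sign for each $k$ in $w_{i+1}$ and then a plus sign for each $k$ in $w_i$. Cancel adjacent pairs $+-$ repeatedly. Then $f_i$ moves the letter of the leftmost remaining plus from $w_i$ to $w_{i+1}$, and $e_i$ moves the letter of the rightmost remaining minus from $w_{i+1}$ to $w_i$.

Thus $\cW$ is the tensor product $B^{1,m_1}\otimes\cdots\otimes B^{1,m_L}$ of one-row Kirillov--Reshetikhin crystals, together with a power of $t$. The $k$th factor records the positions of the letter $k$.

\begin{enumerate}
\item[(D4)] If the dominant weight $\xi$ has level at least $\max_km_k$, then $B(\xi)\otimes\cW$ is a disjoint union of highest weight crystals.
\end{enumerate}
Indeed, $B^{1,m}$ is perfect of level $m$, so that $B(\xi')\otimes B^{1,m}$ is a highest weight crystal of level $m$ whenever $\xi'$ has level $m$ \cite{KMN}. One obtains (D4) by embedding $B(\xi)$ in $B(\xi-\xi')\otimes B(\xi')$ and absorbing one factor at a time. Recording the power of $t$ replaces each component by a family of copies of it.

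\subsection{Cuts}

A \emph{cut} is a pair of integers $(p,p')$ with $p<p'<p+N$. Its \emph{arcs} are the intervals $(p,p']$ and $(p',p+N]$. We always assume that both arcs are longer than $n=m_1+\cdots+m_L$. An index $i$ is \emph{interior} if $i\not\equiv p,p'\pmod N$.

The $s_i$ with $i$ interior generate a product $S_{p,p'}$ of two symmetric groups. Let $\pi_{p,p'}$ be the Demazure operator of its longest element. Let $E_{p,p'}$ send each element of a crystal to the highest element of its component for the interior indices. It is the product of the $e_i^{\max}$ along a reduced word for the longest element. So (D1) and (D2) give the following two statements.
\begin{gather}
\text{If $Z$ is an ideal, then $E_{p,p'}^{-1}(Z)$ is an ideal with character $\pi_{p,p'}\ch Z$.}\label{Saturate}\\
\text{$\key(E_{p,p'}z)$ is the shortest element of $S_{p,p'}\,\key(z)$.}\label{Key}
\end{gather}

The cut determines two alphabets,
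$$X_{p,p'}=x_{p+1}+\cdots+x_{p'}\qquad\text{and}\qquad Y_{p,p'}=t^{-1}x_{p'+1}+\cdots+t^{-1}x_{p+N}.$$
For $f\in\Lambda$ we write $f_{p,p'}=f[X_{p,p'},Y_{p,p'}]$. Let $x=x_{p+1}$ and $y=t^{-1}x_{p'+1}$ be the first variables of these alphabets. Replacing $p$ by $p+1$ removes $x$ from the first alphabet and adds $tx$ at the end of the second. Replacing $p'$ by $p'+1$ removes $y$ from the second alphabet and adds $ty$ at the end of the first.

For $b\in\cW$, let $\bT_{p,p'}(b)$ be the pair of tableaux that are Knuth equivalent to
$$w_{p'}\cdots w_{p+2}w_{p+1}\qquad\text{and}\qquad w_{p+N}\cdots w_{p'+2}w_{p'+1}.$$
The weight of $b$ is $t^d$ times a monomial in the variables of the two alphabets, and we put $\deg_{p,p'}(b)=d$. Finally, let $x^my^{m'}\cdot b$ be obtained from $b$ by adding $m$ letters $1$ to $w_{p+1}$ and $m'$ letters $1$ to $w_{p'+1}$, and multiplying the weight by $x^my^{m'}$.

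\begin{lemma}\label{Dictionary} Let $m,m'\geq0$.
\begin{enumerate}
\item[(a)] The map $b\mapsto(\bT_{p,p'}(b),\deg_{p,p'}(b))$ induces a bijection from the components of $\cW$ for the interior indices to the pairs $(\bT,d)$, where $\bT$ is a bitableau of weight $(m_1,\ldots,m_L)$ and $d\in\ZZ$. The component of $(\bT,d)$ has character $t^d(s_{\sh(\bT)})_{p,p'}$.
\item[(b)] The move $\rho^0_m$ on the letter $1$ is defined on $\bT_{p,p'}(b)$ if and only if $E_{p,p'}b$ has the form $x^m\cdot b'$. In that case its result is $\bT_{p+1,p'}(b')$, and its cost is $\deg_{p,p'}(b)-\deg_{p+1,p'}(b')$. The same holds for $\rho^1_m$, with $y$ and the cut $(p,p'+1)$.
\item[(c)] If $f\in\Lambda$ has degree at most $n$, then
\begin{gather*}
\pi_{p,p'}(x^mf_{p+1,p'})=(H^0_mf)_{p,p'},\qquad \pi_{p,p'}(y^mf_{p,p'+1})=(H^1_mf)_{p,p'},\\
\pi_{p,p'}(x^my^{m'}f_{p+1,p'+1})=(J_{m,m'}f)_{p,p'}.
\end{gather*}
\end{enumerate}
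\end{lemma}

\begin{proof}
(a) This is the RSK correspondence on each arc. The operators $e_i$ and $f_i$ are jeu de taquin slides on two rows, so they preserve the Knuth class of $w_{i+1}w_i$. An element is highest exactly when the words on each arc are the successive rows of a tableau.

(b) By (a), the word $w_{p+1}$ of $E_{p,p'}b$ is the first row of $T^0$. If this row is $1^mv$, then $b'$ has $w_{p+1}=w_{p+N+1}=v$. For the cut $(p+1,p')$ this word leaves the first product and becomes the leftmost factor of the second. Its variable changes from $x$ to $tx$, so the degree drops by $|v|$. The other move is similar.

(c) Let $S_m$ be the Bernstein operator $g\mapsto[z^m]\,\Omega[zX]g[X-1/z]$. It sends $s_\kappa$ to the Jacobi--Trudi determinant $s_{(m,\kappa)}$ \cite[I.5, Example 29]{Mac}. By the Weyl character formula, $\pi_{p,p'}(x^mg[X-x])=(S_mg)[X]$ for $X=X_{p,p'}$, and likewise for the second alphabet. Write $f[X,Y+tz]=\sum_kz^kf_k[X,Y]$. Then $f_{p+1,p'}=\sum_kx^kf_k[X-x,Y]$, while $H^0_mf=\sum_kS_{m+k}f_k$. This proves the first formula, and the second is symmetric. For the third, expand $f[X+tw,Y+tz]$ in powers of $z$ and $w$, and use the Bernstein operators of both alphabets.
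\end{proof}

The following observation about affine permutations will take care of the ties.

\begin{lemma}\label{Exchange}
Let $\sigma\in\tilde S_N$ be the shortest element of $S_{p,p'}\sigma$. Let $\sigma_0$ and $\sigma_1$ be the shortest elements of $S_{p+1,p'}\sigma$ and $S_{p,p'+1}\sigma$. Then at least one of $\sigma_0$ and $\sigma_1$ lies in $S_{p+1,p'+1}\sigma$.
\end{lemma}

\begin{proof}
Put $a_i=\sigma^{-1}(i)$, so that $a_{i+N}=a_i+N$. Left multiplication permutes the positions of this sequence, and the shortest element of a coset is found by sorting the sequence on each arc. By hypothesis, the sequence increases on $(p,p']$ and on $(p',p+N]$.

We obtain $\sigma_1$ by sorting $a_{p'+1}$ into the increasing sequence $a_{p+1},\ldots,a_{p'}$. If $a_{p+1}<a_{p'+1}$, this permutes only the positions in $(p+1,p'+1]$, and so $\sigma_1\in S_{p+1,p'+1}\sigma$.

We obtain $\sigma_0$ by sorting $a_{p+N+1}$ into the increasing sequence $a_{p'+1},\ldots,a_{p+N}$. If $a_{p+1}>a_{p'+1}$, then also $a_{p+N+1}>a_{p'+1}$. So only the positions in $(p'+1,p+N+1]$ are permuted, and $\sigma_0\in S_{p+1,p'+1}\sigma$.
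\end{proof}

\subsection{The charge formula}

Let $\cW=\cW(m_1,\ldots,m_L)$ be the crystal given by the levels of $\bmu$. For a cut $(p,p')$, put
$$C_{\bmu}(p,p')=\{b\in\cW\mid \bT_{p,p'}(b)\text{ has a run of total cost }\deg_{p,p'}(b)\}.$$
This finite set is a union of components for the interior indices. The weight $\xi=\alpha_1\omega_p+\beta_1\omega_{p'}$ has level $\alpha_1+\beta_1\geq\max_km_k$, so (D4) applies to $B(\xi)\otimes\cW$.

\begin{proposition}\label{Crystal}
Suppose that both arcs are longer than $n+L+1$, and let $C=C_{\bmu}(p,p')$. Then
\begin{enumerate}
\item[(a)] $u_\xi\otimes C$ is an ideal of $B(\xi)\otimes\cW$,
\item[(b)] $\ch\, C=(R_{\bmu})_{p,p'}$,
\item[(c)] if $b\in C$ and $t^db\in C$, then $d=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $L=0$, then $C$ is a single element of weight $1$, and the statements hold. Let $L\geq1$. According as the first level of $\bmu$ is $\{\alpha_1\}$, $\{\beta_1\}$ or a tie, put
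$$g=x^{\alpha_1},\quad y^{\beta_1},\quad x^{\alpha_1}y^{\beta_1},\qquad\text{and}\qquad(\bar p,\bar p')=(p+1,p'),\quad(p,p'+1),\quad(p+1,p'+1).$$
Let $\bar\cW$ be the crystal on the letters $2,\ldots,L$. Put $\bar C=C_{\bar\bmu}(\bar p,\bar p')\subseteq\bar\cW$ and $f=R_{\bar\bmu}$. By induction the proposition holds for $\bar C$.

We first claim that
$$Z=u_\xi\otimes(g\cdot\bar C)$$
is an ideal. Let $\bar\xi=\alpha_1\omega_{\bar p}+\beta_1\omega_{\bar p'}$. Since $\alpha$ and $\beta$ are partitions, $\bar\xi$ exceeds the weight attached to $\bar\bmu$ by a dominant weight. So $u_{\bar\xi}\otimes\bar C$ is an ideal, by induction and (D3). Now view $g$ as an element of $B^{1,m_1}$. Its minus signs are cancelled by the plus signs of $u_\xi$. Thus $u_\xi\otimes g$ is a highest element, and its weight is $\bar\xi$ up to a power of $t$. By (D4) it generates a copy of $B(\bar\xi)$. The resulting embedding $B(\bar\xi)\otimes\bar\cW\to B(\xi)\otimes\cW$ maps $u_{\bar\xi}\otimes\bar C$ onto $Z$, which proves the claim.

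Write $E=E_{p,p'}$. The interior operators kill $u_\xi$. Hence $E^{-1}(u_\xi\otimes M)=u_\xi\otimes E^{-1}(M)$ for all $M\subseteq\cW$, and $\pi_{p,p'}$ commutes with multiplication by $e^\xi$.

Suppose that the first level is a single row. By Lemma \ref{Dictionary}(b), $u_\xi\otimes C=E^{-1}(Z)$. Then (a) and (b) follow from (\ref{Saturate}) and Lemma \ref{Dictionary}(c), and (c) follows from the same statement for $\bar C$.

Suppose now that the first level is a tie. Put $m=\alpha_1$, $m'=\beta_1$, $E_0=E_{p+1,p'}$ and $E_1=E_{p,p'+1}$. Then $C=C_0\cup C_1$, where $C_j$ is defined by the runs that begin with a move $\rho^j$.

Consider the injective map
$$\iota:\cW(m',m_2,\ldots,m_L)\to B(\xi)\otimes\cW,\qquad \iota(b')=u_\xi\otimes(x^m\cdot b').$$
It commutes with $e_i$ and $f_i$ for every $i\not\equiv p+1,p'$. Indeed, for $i\equiv p$ the $m$ plus signs of $u_\xi$ cancel the minus signs of the $m$ added letters, and for the other such $i$ neither $u_\xi$ nor the added letters contribute any sign. Therefore
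$$E_0^{-1}(Z)=\iota\bigl(E_0^{-1}(y^{m'}\cdot\bar C)\bigr).$$
Two applications of Lemma \ref{Dictionary}(b) now give the first of the equalities
$$u_\xi\otimes C_0=E^{-1}E_0^{-1}(Z),\qquad u_\xi\otimes C_1=E^{-1}E_1^{-1}(Z),$$
and the second is symmetric. By (\ref{Saturate}) both sets are ideals. So is their union, which proves (a).

Define $C_2$ by $u_\xi\otimes C_2=E^{-1}(Z)$. The monomial $e^\xi x^m$ is invariant under $S_{p+1,p'}$, and $e^\xi y^{m'}$ is invariant under $S_{p,p'+1}$. So (\ref{Saturate}) and Lemma \ref{Dictionary}(c) give
\begin{equation}\label{Three}
\begin{gathered}
\ch\,C_0=(H^0_mH^1_{m'}f)_{p,p'},\qquad\ch\,C_1=(H^1_{m'}H^0_mf)_{p,p'},\\
\ch\,C_2=(J_{m,m'}f)_{p,p'}.
\end{gathered}
\end{equation}
Since the ideal $Z$ is stable under $E_0$ and $E_1$, we have
\begin{equation}\label{Contained}
C_2\subseteq C_0\cap C_1.
\end{equation}

Next we show that for each $b\in\cW$ there is a $j\in\{0,1\}$ such that, for all $d\in\ZZ$,
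\begin{equation}\label{Choice}
t^db\in C_j\quad\text{implies}\quad t^db\in C_2.
\end{equation}
Let $z=u_\xi\otimes E(t^db)$. The element $\sigma=\key(z)$ does not depend on $d$, and by (\ref{Key}) it is shortest in $S_{p,p'}\sigma$. By Lemma \ref{Exchange} we can choose $j$ with $\key(E_jz)\in S_{\bar p,\bar p'}\sigma$. Put $\bar E=E_{\bar p,\bar p'}$. By (\ref{Key}) again, $\bar EE_jz$ and $\bar Ez$ have the same key, and they lie in the same highest weight crystal.

If $t^db\in C_j$, then $E_jz\in Z$, and so $\bar EE_jz\in Z$. By (D2) it follows that $\bar Ez\in Z$. But $Z$ is a union of components for the interior indices of $(\bar p,\bar p')$, because $u_{\bar\xi}\otimes\bar C$ is one. Hence $z\in Z$, which proves (\ref{Choice}).

By (\ref{Contained}) and (\ref{Choice}), we have $C_0\cap C_1=C_2$. Thus $\ch\,C=\ch\,C_0+\ch\,C_1-\ch\,C_2$, and (b) follows from (\ref{Three}) and (\ref{TieOne}). Finally, if $b$ and $t^db$ lie in $C$, then by (\ref{Choice}) and (\ref{Contained}) both lie in $C_{1-j}$. So (c) follows from the same statement for $\bar C$.
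\end{proof}

\begin{theorem}\label{Main}
Let $r\geq2$ and $c$ be integers, and let $\bmu$ be a bipartition. All runs on a $\bmu$-admissible bitableau have the same total cost, and
$$K_{\blam\bmu}(t)=\sum_{\bT\in\cT_{\bmu}\atop\sh(\bT)=\blam}t^{\chg(\bT)}.$$
\end{theorem}

\begin{proof}
Choose $N$ and a cut as in Proposition \ref{Crystal}. The first statement follows from part (c) of that proposition and Lemma \ref{Dictionary}(a). By Theorem \ref{Creation}, part (b), and Lemma \ref{Dictionary}(a),
$$(Q_{\bmu})_{p,p'}=\ch\,C_{\bmu}(p,p')=\sum_{\bT\in\cT_{\bmu}}t^{\chg(\bT)}(s_{\sh(\bT)})_{p,p'}.$$
Each alphabet has more than $n$ variables, so we may compare the coefficients of $s_{\blam}$.
\end{proof}

By Proposition \ref{Identify}, the theorem gives the stalks of all the complexes $\mathrm{IC}(\bar\cO,\cE)$ in a block with relative Weyl group $W_n$. In particular, by (\ref{Springer}), the multiplicity of $\chi^{\blam}\otimes\varepsilon_{\bmu}$ in $H^{2i}(\cB_u)$ is the number of $\bmu$-admissible bitableaux of shape $\blam$ and charge $\dim\cB_u-i$.

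\vspace{.15cm}
\noindent\textbf{Remarks.}
\begin{enumerate}
\item If $c>n$ and $r=2c$, then the rows come in the order $\alpha_1,\beta_1,\alpha_2,\ldots$, and there are no ties. The $K_{\blam\bmu}(t)$ are then Shoji's polynomials for limit symbols. By Achar and Henderson \cite{AH}, Theorem \ref{Main} therefore also gives the local intersection cohomology of orbit closures in the enhanced nilpotent cone.
\item The proof of Proposition \ref{Crystal} uses only that $\alpha$ and $\beta$ are partitions. It applies to any way of shuffling their rows into levels.
\end{enumerate}

\section{Some consequences}

\subsection{The even orthogonal groups}\label{SectionD}

One block remains, namely the Springer block of $\SO_{2n}$. Here $c=0$, and the Weyl group $W_n'$ has index two in $W_n$. If $\kappa\neq\nu$, then $\chi^{(\kappa,\nu)}$ and $\chi^{(\nu,\kappa)}$ restrict to the same irreducible character of $W'_n$. On the other hand, $\Res\,\chi^{(\kappa,\kappa)}=\chi^{\kappa,+}+\chi^{\kappa,-}$.

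We choose the signs so that $\delta^\kappa=\chi^{\kappa,+}-\chi^{\kappa,-}$ takes the value $2^{\ell(\nu)}\chi^\kappa(\nu)$ on a permutation of cycle type $2\nu$. Then $\delta^\kappa$ takes the opposite value on the other $W_n'$-class in the same $W_n$-class, and vanishes elsewhere \cite[\S10.4]{GP}.

For an irreducible character $\phi$ of $W'_n$, let $Q'_\phi$ be the graded character on the right side of (\ref{Springer}). Facts (G1) and (G2) hold for $W_n'$, with $a(\phi)=a(\bmu)$ when $\phi$ occurs in $\Res\,\chi^{\bmu}$. So $Q'_\phi$ is characterized by (Q1) and (Q2) for $W'_n$.

\begin{theorem}\label{TypeD}
Let $c=0$, and let $r=2$ or $4$ according as $q$ is odd or even.
\begin{enumerate}
\item[(a)] If $\bmu=(\alpha,\beta)$ with $\alpha\neq\beta$, and $\phi=\Res\,\chi^{\bmu}$, then
$$Q'_\phi=\sum_{\bT\in\cT_{\bmu}}t^{\chg(\bT)}\,\Res\,\chi^{\sh(\bT)}.$$
\item[(b)] If $\bmu=(\alpha,\alpha)$ and $\phi=\chi^{\alpha,\pm}$, then every bitableau of weight $2\alpha$ is admissible, and
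$$Q'_\phi=\sum_{T^0\neq T^1}t^{\chg(\bT)}\,\Res\,\chi^{\sh(\bT)}+\sum_{T^0=T^1}t^{\chg(\bT)}\,\chi^{\sh(T^0),\pm},$$
where the sums are over unordered pairs $\bT=\{T^0,T^1\}$ of total weight $2\alpha$.
\end{enumerate}
\end{theorem}

\begin{proof}
We have $a(\kappa,\nu)=a(\nu,\kappa)$. By Frobenius reciprocity, $\Res\,Q_{\bmu}$ is orthogonal to every irreducible character $\phi'$ with $a(\phi')<a(\bmu)$. It differs from $\Res\,\chi^{\bmu}$ by a combination of such characters. Hence $\Res\,Q_{\bmu}$ is the sum of the $Q'_\phi$ over the constituents $\phi$ of $\Res\,\chi^{\bmu}$. With Theorem \ref{Main}, this proves (a).

In (b) every level is a tie, and at a tie one of the two orders is always defined. So every bitableau of weight $2\alpha$ is admissible. Exchanging $T^0$ and $T^1$ preserves the charge. By the first paragraph, the sum of the two formulas in (b) is therefore correct.

It remains to check their difference. The character values above give $\langle\delta^\kappa,\delta^{\nu}\rangle_t=2\langle s_\kappa[X(1-t^2)],s_{\nu}\rangle$. Each $\delta^\kappa$ is orthogonal to all restrictions from $W_n$. Also $a(\kappa,\kappa)=|\kappa|+4\sum_i(i-1)\kappa_i$. The orthogonality and triangularity of the Hall--Littlewood functions \cite[III.4, III.6]{Mac} now show that
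$$Q'_{\chi^{\alpha,+}}-Q'_{\chi^{\alpha,-}}=\sum_\kappa K_{\kappa\alpha}(t^2)\,\delta^\kappa,$$
where $K_{\kappa\alpha}$ is the Kostka--Foulkes polynomial.

By \cite{LS}, it now suffices to show that the charge of $(T,T)$ is twice the classical charge of $T$. Let the first row of $T$ be $1^{\alpha_1}v$. Let $\bar T$ be the tableau Knuth equivalent to $v$ followed by the word of the other rows. The classical charge of $T$ is $|v|$ plus that of $\bar T$. The set $C_2$ in the proof of Proposition \ref{Crystal} corresponds to transferring both first rows at the same time. So (\ref{Contained}) gives $\chg(T,T)=2|v|+\chg(\bar T,\bar T)$, and we conclude by induction.
\end{proof}

\subsection{Green functions and generalized Gelfand-Graev characters}

Let $G$ be $\Sp_{2n}$ or $\SO_{2n+1}$, and take $r$ and $c$ from its Springer block. Let $T_w$ be a maximal torus of type $w\in W_n$, with Deligne--Lusztig characters $R_{T_w}(\theta)$.

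By Shoji \cite{Sh83,Sh07}, each unipotent class $\cO$ contains a split element $u\in G(\FF_q)$. The $G(\FF_q)$-classes in $\cO(\FF_q)$ have representatives $u_h$ indexed by $h\in A(u)$, and
$$R_{T_w}(\theta)(u_h)=\sum_iq^i\,\mathrm{Tr}\bigl((w,h),H^{2i}(\cB_u)\bigr).$$
Combining this with (\ref{Springer}) and Theorem \ref{Main} gives the Green functions.

\begin{corollary}\label{Green}
For every $q$, $w$, $\theta$ and $h$,
$$R_{T_w}(\theta)(u_h)=\sum_{\bmu\atop\cO_{\bmu}=\cO}\varepsilon_{\bmu}(h)\sum_{\bT\in\cT_{\bmu}}q^{a(\bmu)-\chg(\bT)}\,\chi^{\sh(\bT)}(w).$$
\end{corollary}

Now assume that the characteristic is large, as in \cite{Lu92} (see \cite{Ta} for weaker hypotheses). Let $\Gamma_u$ be Kawanaka's generalized Gelfand-Graev character, of degree $q^{-\dim\cO/2}|G(\FF_q)|$. Define
$$\Gamma_{\cO}=\frac1{|A(u)|}\sum_{h\in A(u)}\Gamma_{u_h}\qquad\text{and}\qquad
\Psi_{\blam}=\frac1{|W_n|}\sum_{w\in W_n}\mathrm{sgn}(w)\chi^{\blam}(w)\sum_\theta R_{T_w}(\theta),$$
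where $\theta$ runs over all the linear characters of $T_w(\FF_q)$.

\begin{corollary}\label{GGG}
Let $\bmu$ correspond to $\cO$ with its trivial local system. Then
$$\Gamma_{\cO}=\sum_{\bT\in\cT_{\bmu}}q^{\chg(\bT)}\,\Psi_{\sh(\bT)}.$$
\end{corollary}

\begin{proof}
The function $\sum_\theta R_{T_w}(\theta)$ is $|T_w(\FF_q)|$ times the Green function of $T_w$. For the trivial local system, Lusztig's formula \cite[\S7]{Lu92} therefore reads $\Gamma_\cO=\sum_{\blam}K_{\blam\bmu}(q)\Psi_{\blam}$. Apply Theorem \ref{Main}.
\end{proof}

\noindent\textbf{Remarks.}
\begin{enumerate}
\item The inner product of $\Gamma_\cO$ with the unipotent almost character indexed by $\chi^{\blam}\otimes\mathrm{sgn}$ is thus the sum of $q^{\chg(\bT)}$ over the $\bT\in\cT_{\bmu}$ of shape $\blam$. Passing to irreducible characters brings in Lusztig's Fourier matrices, and we do not remove the signs that they introduce.
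\item The groups $\mathrm{Spin}$ have further blocks in odd characteristic, on which the kernel of $\mathrm{Spin}\to\SO$ acts nontrivially. These blocks are not treated here.
\end{enumerate}

\end{document}
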